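# Convergence of stable quadrangulations to the stable sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Apply the Cori–Vauquelin–Schaeffer bijection to a uniformly labelled critical Galton–Watson tree with $n$ vertices. We prove that if the offspring law is attracted to a stable law of index $\alpha\in(1,2]$, then the rescaled quadrangulation converges to the $\alpha$-stable sphere, and that this space is homeomorphic to the two-dimensional sphere. For $\alpha<2$, these are the two parts of a conjecture of Archer, Carrance and Ménard. For $\alpha=2$, the limit is the Brownian sphere for every such offspring law. We view the quadrangulation as a disc glued to itself along the tree, and show that this gluing commutes with the scaling limit. The proof does not use re-rooting invariance of the map.

## 1 Introduction

### 1.1 Overview

#### 1.1.1 Quadrangulations built from labelled trees

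The Cori–Vauquelin–Schaeffer bijection [CS04] turns a labelled plane tree into a planar quadrangulation with a marked vertex. The labels record distances to that vertex. A uniform tree gives a uniform quadrangulation. In this case Le Gall [LG13] and Miermont [Mie13] proved convergence to the Brownian sphere, which is homeomorphic to $\mathbb S^2$ by [LGP08].

The labels only describe distances to one point. To reach the other distances, both proofs use that the marked vertex is a uniform sample from the map and can therefore be resampled. Later results for other ensembles, such as [AA21, CMR25], rely on the same symmetry. It is not available when the uniform tree is replaced by a general Galton–Watson tree.

#### 1.1.2 Stable quadrangulations

Archer, Carrance and Ménard [ACM24a] studied the quadrangulations obtained from trees whose offspring law has a stable tail of index $\alpha\in(1,2)$. They proved that subsequential scaling limits exist and have Hausdorff dimension $2\alpha/(\alpha-1)$. They also introduced a candidate limit, the *$\alpha$-stable sphere*, and conjectured that the limit is unique and spherical. We prove both statements. These maps should not be confused with Boltzmann maps with large faces [CMR25], or with their duals.

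#### 1.1.3 Gluing and scaling limits

Cutting the quadrangulation along the tree produces a disc in which distances are explicit functions of the labels. The map is recovered by gluing the two sides of the tree back together. The stable sphere is defined by the same gluing in the continuum, where only paths that cross the tree finitely many times are counted. A discrete geodesic might cross the tree an unbounded number of times and be much shorter than all such paths.

Gwynne and Miller [GM21] overcame the same difficulty for two half-planar quadrangulations glued along a self-avoiding walk. They use a Markov property to explore both sides of the interface, and show that it is inefficient for a path to stay near the interface. They then cover the crossings of a geodesic by regions in which it can be re-routed so as to cross only once.

We also re-route geodesics, but for an interface that is dense in the limiting space. In [GM21], re-routing loses a constant factor, which is removed by improving an optimal Lipschitz constant. Here each re-routing has an additive cost, and we find a scale at which the total cost is negligible.

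### 1.2 Main results

Let $\mu$ be a law on $\{0,1,2,\dots\}$ with mean one and $\mu(1)<1$, in the domain of attraction of a stable law of index $\alpha\in(1,2]$. Choose $B_n$ so that, for i.i.d. $\xi_i$ with law $\mu$, the variable $(\xi_1+\dots+\xi_n-n)/B_n$ converges in law to a variable with Laplace transform $e^{\lambda^\alpha}$. Put
$$N=N_n=(n/B_n)^{1/2}.$$

Let $T_n$ be a $\mu$-Galton–Watson tree conditioned to have $n$ vertices, for those $n$ for which this is possible. Give it labels $\ell$ which vanish at the root and have i.i.d. uniform increments in $\{-1,0,1\}$ along the edges. Add a vertex $v_*$. Join each corner to its *successor*, which is the next corner in the cyclic contour order with a smaller label, or $v_*$ if there is none. Erasing the tree edges leaves a quadrangulation $Q_n$. Let $d_n$ be its graph distance and $\nu_n$ the uniform measure on its vertices.

Let $H$ be the normalized excursion of the $\alpha$-stable height process. Given $H$, let $Z$ be the continuous centred Gaussian process with $\mathbb E[Z_sZ_t\mid H]=\min_{[s,t]}H$ for $s\le t$. We regard both as functions on the circle $\mathbb R/\mathbb Z$. For a function $g$ on the circle, set
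$$d_g(s,t)=g_s+g_t-2\max\Big(\min_{[s,t]}g,\ \min_{[t,s]}g\Big),$$
where $[s,t]$ and $[t,s]$ are the two arcs between $s$ and $t$. Define
$$D^*(s,t)=\inf\sum_{i=0}^k d_Z(s_i,t_i),\tag{1.1}$$
where the infimum is over all $k$ and all sequences with $s_0=s$, $t_k=t$ and $d_H(t_i,s_{i+1})=0$. The *$\alpha$-stable sphere* $\mathbf S_\alpha$ is the quotient of the circle by $\{D^*=0\}$, equipped with $D^*$ and the image $\mathrm{Vol}$ of Lebesgue measure.

**Theorem 1.1.** *In law for the Gromov–Hausdorff–Prokhorov topology,*
$$\big(V(Q_n),\ \sqrt{3/2}\,N^{-1}d_n,\ \nu_n\big)\longrightarrow(\mathbf S_\alpha,D^*,\mathrm{Vol}).$$

**Theorem 1.2.** *Almost surely, for all $s,t$, we have $D^*(s,t)=0$ if and only if $d_H(s,t)=0$ or $d_Z(s,t)=0$. The space $\mathbf S_\alpha$ is almost surely homeomorphic to $\mathbb S^2$.*

If $\mu$ has finite variance $\sigma^2$, then $B_n=\sigma\sqrt{n/2}$ and $H$ is $\sqrt2$ times a Brownian excursion. Theorem 1.1 then takes the following form.

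**Corollary 1.3.** *If $\mu$ has finite variance $\sigma^2$, then $(V(Q_n),(3\sigma/4)^{1/2}n^{-1/4}d_n,\nu_n)$ converges in law to the Brownian sphere.*

For geometric $\mu$ this is the theorem of [LG13, Mie13], and for $\alpha=2$ Theorem 1.2 is due to [LG07, LGP08]. We do not use those results. We know of no earlier proof of Corollary 1.3 for general $\mu$.

### 1.3 Outline

In **Section 2** we recall the spine decomposition and the scaling limit of the labelled tree, and prove two elementary lemmas.

In **Section 3** we put geodesics in a normal form, called a route, in which crossings of the tree appear as jumps. This rests on the familiar fact that a geodesic need meet another geodesic in only one segment.

In **Section 4** we show that it is expensive for a route to advance along the contour while its label stays almost constant. The renormalization used there follows an argument of Curien, Hutchcroft and Nachmias for causal maps [CHN20]. The layers we use are analogous to those of [CLG19]. We deduce that a route whose label almost only decreases is unlikely to catch up with a given branch of the tree.

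In **Section 5** we show that, at any given scale, most significant crossings force a route either to be long or to oscillate at that scale. A route of bounded length cannot oscillate often at every scale. Hence at some scale there are few crossings, and we re-route there.

In **Section 6** we transfer these estimates to $T_n$ and prove the theorems. The topological argument follows [LGP08].

## 2 Preliminaries

### 2.1 Notational conventions

A *scale* is a power of two. The constants $C,c>0$ depend only on $\mu$ and may change from line to line. We set $\beta=2/(\alpha-1)\ge2$. Until Section 6, $N$ is simply a large parameter.

Let $\mathcal T$ be the unconditioned labelled Galton–Watson tree. For a vertex $x$, let $S_x$ consist of $x$ and its descendants. The contour visits $S_x$ during an interval that runs from the *first corner* of $x$ to its *last corner*. We use this convention at the root of $\mathcal T$ as well.

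We call $S_x$ *$r$-deep* if it contains a label at most $\ell(x)-r$, and we put
$$p(r)=\mathbb P[\mathcal T\text{ is }r\text{-deep}].$$
An *$h$-entry* of $S_x$ is a vertex with label $\ell(x)-h$ whose strict ancestors in $S_x$ all have larger labels. Let $Y_h$ be the number of $h$-entries of $\mathcal T$.

Suppose that a depth-first exploration, in either direction, discovers $x$ at a stopping time. Then $S_x$, with shifted labels, is a copy of $\mathcal T$ independent of the past. We say that it is *fresh*. In particular, the subtrees at the $h$-entries are i.i.d. given $Y_h$, and $(Y_h)$ is a Galton–Watson process.

### 2.2 The random spine

The *random spine* is a path $z_0,z_1,\dots$ whose labels $\ell_j$ form a random walk from $0$ with uniform steps in $\{-1,0,1\}$. Independently, $z_j$ carries $i$ hanging subtrees on its left and $i'$ on its right with probability $\mu(i+i'+1)$. These subtrees are independent copies of $\mathcal T$, attached by edges with independent uniform label increments. The spine extends to a two-sided one, whose law is invariant under shifts and reversal up to a shift of the labels.

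We use the many-to-one formula [LPP95]:
$$\mathbb E\sum_{x\in\mathcal T,\ |x|=j}F(\mathcal T^x)\,G(S_x)=\mathbb E[F(z_0,\dots,z_j)]\ \mathbb E[G(\mathcal T)].\tag{2.1}$$
Here $\mathcal T^x$ is $\mathcal T$ marked at $x$, with the strict descendants of $x$ removed. On the right, the spine comes with the subtrees hanging before $z_j$. Summing over $j$ extends (2.1) to stopping times of the labels. For example, $\mathbb E Y_h=1$.

**Lemma 2.1.**

(a) *For $M,r\ge1$, we have $cM^{-\beta-1}\le p(Mr)/p(r)\le CM^{-3/2}$. For fixed $M$, we have $\limsup_{r\to\infty}p(Mr)/p(r)\le CM^{-2}$.*

(b) *A given spine vertex carries an $r$-deep hanging subtree with probability at most $Cr^{-2}$.*

(c) *Let $L,x,N\ge1$. With probability at least $1-CLx^{-2}$, at most $1/p(xN)$ subtrees hang from $z_0,\dots,z_{\lfloor LN^2\rfloor}$, and none is $xN$-deep.*

*Proof.* Let $f$ be the generating function of $\mu$. The function $\psi(s)=f(1-s)-1+s$ is convex and regularly varying at $0$ with index $\alpha$. Let $q(k)$ be the probability that $\mathcal T$ has height at least $k$. By Slack's theorem [Sla68], $q$ is regularly varying with index $-1/(\alpha-1)$, and $\psi(q(k))/q(k)\asymp1/k$.

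We claim that $p(r)\asymp q(r^2)$. The lower bound follows by looking at the label of the leftmost vertex at height $\lceil r^2\rceil$. For the upper bound, apply (2.1) to the $r$-entries of height less than $\varepsilon r^2$. This gives
$$p(2r)\le q(\varepsilon r^2)+e^{-1/(2\varepsilon)}p(r).$$
For small fixed $\varepsilon$, the ratio $R(r)=p(r)/q(r^2)$ thus satisfies $R(2r)\le C+R(r)/2$, so it is bounded. Part (a) now follows from Potter's bounds.

For large $r$, the probability in (b) is
$$1-f'(1-p(r))=\psi'(p(r))\le\psi(2p(r))/p(r)\le Cr^{-2}.$$
Part (c) follows from (b), since among more than $1/p(xN)$ independent subtrees, one is $xN$-deep with probability at least $1-1/e$. ∎

### 2.3 Scaling limit of the labelled tree

Let $H_n(t)$ and $Z_n(t)$ be the height and the label at contour time $(2n-2)t$ in $T_n$. Let $X_n(t)$ be the Łukasiewicz path at time $nt$. By [Duq03] and [Mar20], respectively, we have the convergences in law
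$$(X_n/B_n,\ H_n/N^2)\to(X,H),\qquad (H_n/N^2,\ \sqrt{3/2}\,Z_n/N)\to(H,Z).\tag{2.2}$$
Here $X$ is the normalized stable excursion. The topology is Skorokhod's for $X_n$ and uniform for the other processes.

We use the following standard almost sure facts [DLG05]. The function $H$ is positive on $(0,1)$ and is not monotone on any interval. If $d_H(s,t)=0$, then $Z_s=Z_t$. The classes of $\{d_H=0\}$ are finite, except that for $\alpha<2$ each jump time $s$ of $X$ gives an infinite class. That class is the closure of the set of passage times
$$\inf\{t>s:X_t<X_s-x\},\qquad 0\le x<X_s-X_{s-}.\tag{2.3}$$

### 2.4 Two elementary lemmas

A real sequence is *$s$-descending* if no term exceeds an earlier one by more than $s$. It is *$s$-monotone* if it or its reversal is $s$-descending. The first lemma is a known property of truncated variation; see [Ło17].

**Lemma 2.2.** *Consider a finite sequence of total variation at most $V$. Let $\mathcal N(s)$ be the largest number of non-overlapping intervals on which it is not $s$-monotone. Then $\sum_\rho\rho\,\mathcal N(\delta\rho)\le2V/\delta$ for all $\delta>0$, where the sum is over scales.*

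*Proof.* Let $\mathcal A(s)$ be the largest number of increments in a subsequence whose increments alternate in sign and exceed $s$ in absolute value. Choosing a rise and a fall alternately in successive intervals shows that $\mathcal N\le\mathcal A$. Since $\mathcal A$ is non-increasing, it suffices to prove $\int_0^\infty\mathcal A\le V$.

We may assume that the increments of the sequence alternate in sign. Take one of smallest size $a$ and delete its two endpoints. If it is the first or last increment, delete only its outer endpoint. This lowers the variation by $2a$, respectively $a$. It lowers $\mathcal A(s)$ by $2$, respectively $1$, for $s<a$, and leaves $\mathcal A(s)$ unchanged for $s\ge a$. The claim follows by induction. ∎

The second lemma is a Peierls bound. It concerns a random family of finite sequences, called *chains*. Each term of a chain has a positive integer *gap* and may or may not be *bad*.

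**Lemma 2.3.** *For $C_0,G\ge1$ there is $\eta>0$ with the following property. Suppose that, for all $K$, all $g_1,\dots,g_K$ and all $\mathcal I\subset\{1,\dots,K\}$, the expected number of chains with these gaps whose terms in $\mathcal I$ are bad is at most*
$$a\,\eta^{|\mathcal I|}\prod_{i=1}^K C_0g_i^{C_0}.$$
*Then, for $K_0\ge1$, outside an event of probability $a2^{1-K_0}$, every chain with $K\ge K_0$ and $\sum g_i\le GK$ has at most $K/2$ bad terms.*

*Proof.* The expected number of offending chains of length $K$ is at most
$$a\Big(2\eta^{1/2}e^G\sum_{g\ge1}C_0g^{C_0}e^{-g}\Big)^K.$$
For small $\eta$ this is at most $a2^{-K}$. ∎

## 3 Routes in the glued map

This section is deterministic. Fix a finite labelled plane tree.

### 3.1 Moves

A *state* is a pair $(c,y)$, where $c$ is a corner and $y\le\ell(c)$ is an integer called the *level*. It represents the vertex of label $y$ in the sequence of successors of $c$. We call $(c,\ell(c))$ a *top* of the vertex at $c$. There are three kinds of *moves*, each allowed in both directions:

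- A *vertical move* joins $(c,y)$ to $(c,y-1)$.
- A *horizontal move* joins $(c,y)$ to $(c^+,y)$, where $c^+$ is the next corner, provided that $y<\ell(c)$.
- A *jump* joins two tops of the same vertex.

The *length* of a sequence of moves is its number of vertical moves. Its *range* is the difference between its highest and lowest levels.

An edge from a corner to its successor is realized by one vertical move followed by horizontal moves. All states at level $\min\ell-1$ are horizontally connected, and they represent $v_*$. Hence every path in the quadrangulation between tree vertices lifts to a sequence of moves of the same length.

### 3.2 Crossings and routes

A *crossing* of $S_x$ is a sequence of moves that advances in contour order from the first corner of $x$ to its last corner. Each of its jumps must go from the first to the last corner of some vertex $w$; we say that such a jump *skips* $S_w$. The reversal of a crossing is also called a crossing. The initial and final levels are arbitrary.

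Let $z_0,\dots,z_m$ be a path in the tree, and regard the tree as rooted at $z_0$. A *route* from $z_0$ to $z_m$ traverses each edge of the path once, in order, by a horizontal move on its left or right side. At each interior vertex $z_j$ it does one of two things:

- It stays on its side and crosses, in turn, all subtrees hanging on that side.
- It makes a single jump from its arrival corner to one of the two corners from which it can leave towards $z_{j+1}$.

Vertical moves are allowed at every corner. A route does not involve the subtrees hanging from $z_0$ or $z_m$, and its reversal is a route. We say that it *$s$-approaches* $z_j$ if it visits a corner of $z_j$ at a level at least $\ell(z_j)-s$. A route cannot change sides without $0$-approaching the path.

**Lemma 3.1.** *Any sequence of moves from a top of $u$ to a top of $v\ne u$ can be replaced by a route from a top of $u$ to a top of $v$ that is no longer.*

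*Proof.* Among the shortest sequences, take one with the fewest non-vertical moves. It never returns to a corner it has left, since the intervening part could be replaced by vertical moves. It jumps at most once at each vertex, since two jumps could be merged.

Each tree edge splits the corners into two sets, which are joined only by the two horizontal moves along that edge. So the sequence traverses each edge between $u$ and $v$ exactly once. It either avoids a given subtree hanging off this path or runs through it from one end to the other. The same holds for subtrees of these subtrees.

At a vertex where there is no jump, the sequence therefore passes the corners in order. At a vertex $w$ where there is a jump, replace everything between the first arrival at $w$ and the final departure by a climb, one jump and a descent. This is no longer, because the original reaches level $\ell(w)$. Finally, replace the parts before the first edge and after the last edge of the path by vertical moves. ∎

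### 3.3 Simplifications

A *loose path* is a sequence of moves in which a horizontal move is permitted whenever both of its states exist. A *$(J,s)$-simplification* of a sequence $\gamma$ is a loose path with the same first and last states, at most $J$ jumps, and length at most $|\gamma|+s$.

Let $d^\circ(c,c')$ be defined from the cyclic sequence of corner labels in the same way as $d_g$ is defined from $g$. By following successors, the vertices at $c$ and $c'$ are at graph distance at most $d^\circ(c,c')+2$.

**Lemma 3.2.**

(a) *Let $r$ be an integer. A portion of a crossing that skips no $r$-deep subtree has a $(0,2r)$-simplification.*

(b) *A loose path without jumps from $(c,\ell(c))$ to $(c',\ell(c'))$ has length at least $d^\circ(c,c')$. This value is attained.*

*Proof.* For (a), descend by $r$, follow the original portion $r$ levels lower, and climb back at the end. Each jump can now be replaced by horizontal moves. For (b), the path must visit every corner of one of the two arcs between $c$ and $c'$, at a level no higher than the label of that corner. ∎

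## 4 Estimates for routes

The estimates in this section all come from one fact. An $R$-deep tree is about $(R/r)^\beta$ subtrees of depth $r$ wide, whereas passing below it takes only about $R/r$ steps of size $r$.

### 4.1 Flat crossings are long

For a scale $r$, call a crossing of $S_x$ *$r$-central* if all its levels lie in $[\ell(x)-3r/4,\ \ell(x)-r/4]$.

**Proposition 4.1.** *For all $b,\eta>0$ there is $a\in(0,1)$ such that the following holds for all large scales $r$. The probability that $\mathcal T$ is $r$-deep and has an $r$-central crossing of range at most $ar$ and length at most $br$ is at most $\eta p(r)$.*

We start with an observation. Let $m\ge4$ be a scale. Suppose that a crossing of $\mathcal T$ has range at most $m/4$ and highest level $y\le-m/2$. Let $h$ be the multiple of $m/4$ for which
$$y\le-h-m/4<y+m/4.\tag{4.1}$$
The crossing jumps only at labels below $-h$, so it skips no $h$-entry. It therefore contains an $m$-central crossing of the subtree at every $h$-entry.

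*Proof of Proposition 4.1.* *Step 1: deep trees are wide.* Let $\varepsilon>0$ and $r\ge16$. Let $W$ be the event that $Y_h\le\varepsilon/p(r)$ for some integer $h\in[r/8,3r/4]$. If $W$ occurs and $\mathcal T$ is $r$-deep, then one of the entries at the first such $h$ carries an $r/4$-deep subtree. By the Markov property of $(Y_h)$,
$$\mathbb P[W,\ \mathcal T\text{ is }r\text{-deep}]\le p(r/8)\,\frac{\varepsilon\,p(r/4)}{p(r)}\le C\varepsilon p(r).$$

*Step 2: passing to a larger scale.* Fix $\lambda>0$. Call a tree *$m$-costly* if it is $m$-deep and all its $m$-central crossings have length greater than $\lambda m$. Suppose that
$$\mathbb P[\mathcal T\text{ is }m\text{-costly}]\ge p(m)/2\tag{4.2}$$
for some scale $m\ge4$. Let $r=Mm$, where $M\ge4$ is a scale.

For an $r$-central crossing of range at most $m/4$, the number $h$ in (4.1) takes one of at most $3M$ values in $[r/8,3r/4]$. Given $Y_h>\varepsilon/p(r)$, the number of $m$-costly subtrees at the $h$-entries is binomial. Its mean is at least $c\varepsilon M^{3/2}$ by Lemma 2.1(a). Also $\mathbb P[Y_h>0]\le Cp(r)$.

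Combining a Chernoff bound with Step 1 gives an exceptional event of probability at most
$$\big(C\varepsilon+CMe^{-c\varepsilon M^{3/2}}\big)p(r).\tag{4.3}$$
Outside this event, if $\mathcal T$ is $r$-deep, then every $r$-central crossing of range at most $r/(4M)$ has length at least
$$c\varepsilon M^{3/2}\lambda m=c\varepsilon M^{1/2}\lambda r.\tag{4.4}$$

*Step 3: induction.* Choose $\varepsilon$ and then $M=M_0$ so that (4.3) is at most $p(r)/2$ and $c\varepsilon M_0^{1/2}>1$. Set $\lambda=1/(4M_0)$. We claim that (4.2) holds at all scales.

An $r$-central crossing of an $r$-deep tree has length at least one. Indeed, at a constant level $y$ it would have to visit the last corner of a $(-y)$-entry, and the horizontal move from that corner to the next is forbidden. This proves (4.2) at scales below $4M_0$.

At a scale $r\ge4M_0$, a crossing of range greater than $r/(4M_0)$ has length greater than $\lambda r$. Step 2 deals with the other crossings. The claim follows by induction.

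Now apply Step 2 once more with this $\lambda$. Take $\varepsilon$ small and then $M$ large, so that (4.3) is at most $\eta p(r)$ and (4.4) exceeds $br$. The proposition holds with $a=1/(4M)$. ∎

### 4.2 Descending routes do not catch the spine

For an integer $h\ge1$, let $\kappa(h)$ be the first $j$ for which $\ell_j-\min_{i\le j}\ell_i=2h$. Note that $\mathbb E\kappa(h)\le Ch^2$. We call a route descending or monotone when its sequence of levels is.

**Proposition 4.2.** *Let $A\ge1$ and $\eta>0$, and let $\theta\le1/4$ be a negative power of two. There is $\delta\in(0,1/4)$ such that, for all large scales $\rho$, the following holds with probability at least $1-\eta$. No $\delta\rho$-descending route from $z_0$ of length at most $A\rho$ can $\delta\rho$-approach a vertex $z_j$ with $j\ge\kappa(\theta\rho)$ and $\ell_j\ge-10\rho$.*

After time $\kappa(\theta\rho)$ the route is well below the spine. We bound its progress along the contour by an exploration that does not depend on the route.

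*Proof.* Put $h=\theta\rho$ and $\kappa=\kappa(h)$. Let $b\ge1$ be large, and let $a$ be given by Proposition 4.1 for $b$ and $\eta=1/2$. Let $M\ge8/\theta$ be a large scale, and set
$$\Delta=\rho/M,\qquad r=8\Delta,\qquad\delta=a/M.$$
A *barrier* is an $r$-deep subtree with no $r$-central crossing of range at most $ar$ and length at most $br$. A fresh subtree is a barrier with probability at least $p(r)/2$.

*Step 1: stages of the route.* Suppose that an offending route exists. Keep the part from its arrival at $z_\kappa$ until its first subsequent $\delta\rho$-approach of the spine. Shift the labels so that $\ell_\kappa=0$.

Before $z_\kappa$, the route passed a spine vertex of label $-2h$. Its levels are therefore at most $-2h+\delta\rho$. They are at least $-11\rho$, since the route is $\delta\rho$-descending and approaches a vertex whose original label is at least $-10\rho$. In particular, the spine has not yet reached $-12\rho$.

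The part we kept stays on one side. We treat the left side; for the right side, explore in the reverse order.

*Stage $i$* is the period during which the lowest level so far lies in $(-(i+4)\Delta,-(i+3)\Delta]$. Only indices $h/\Delta\le i\le11M$ occur. During stage $i$, all levels lie in $(-(i+4)\Delta,-(i+2)\Delta]$. So any crossing of the subtree at an $i\Delta$-entry made within that stage is $r$-central.

Such a crossing of a barrier either has length greater than $br$ or lowers the running minimum by more than $ar-\delta\rho\ge7a\Delta$. Hence fewer than
$$k=\lceil AM/(8b)\rceil+\lceil1/a\rceil+1$$
barriers at $i\Delta$-entries are crossed within stage $i$.

*Step 2: a dominating exploration.* In a tree with root label $0$, define contour times $\tau_i$ as follows. Start with $\tau_{h/\Delta-1}=0$. For $i=h/\Delta,\dots,11M$, go through the $i\Delta$-entries that begin after $\tau_{i-1}$ and *mark* their subtrees, until $k$ barriers have been marked. Let $\tau_i$ be the last corner of the last marked subtree. If the entries run out first, set $\tau_i=\infty$.

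Apply this to the tree rooted at $z_\kappa$. We claim that at the end of stage $i$ the route is not beyond $\tau_i$. Otherwise, by induction, it passes all $k$ barriers marked in round $i$ during stage $i$. It cannot skip any of them, since their roots and ancestors have labels at least $-i\Delta$. So it crosses all of them, contrary to Step 1.

Suppose that the approach occurs in stage $i$. The vertex approached has label below $-i\Delta$. Hence the $i\Delta$-entry on the spine begins no later than $\tau_i$. For the smallest index $i'$ with this property, the $i'\Delta$-entry on the spine begins after $\tau_{i'-1}$, and so it is marked. Thus the spine enters a marked subtree before reaching $-12\rho$. This event depends only on the spine up to that time and on the subtrees to its left.

*Step 3: the first moment.* By (2.1), the probability of this event is the expected number of $12\rho$-entries of $\mathcal T$ that lie in marked subtrees. Each subtree is fresh when it is marked, so it contains on average one such entry.

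Nothing is marked unless $\mathcal T$ is $h$-deep. Given that an $h$-entry has been discovered, each round marks on average at most $2k/p(r)$ subtrees. Counting both sides of the spine, an offending route exists with probability at most $44Mk\,p(h)/p(r)$. By Lemma 2.1(a), for large $\rho$ this is at most
$$C\theta^{-2}\Big(\frac Ab+\frac1{aM}\Big).$$
Choose $b$ large and then $M$ large. ∎

### 4.3 Short routes

The next proposition is needed only for Theorem 1.2.

**Proposition 4.3.** *For $L\ge1$ and $\tau,\eta>0$ there is $\delta>0$ such that, for large $N$, the following holds with probability at least $1-\eta$. Consider any route of length at most $\delta N$ from $z_i$ to $z_k$, where $0\le i<k\le LN^2$. Let $y$ be its initial level, and let $j\ge i+\tau N^2$.*

(a) *The route does not $\delta N$-approach $z_j$.*

(b) *Every subtree hanging from $z_j$ that the route crosses has all its labels at least $y-\tau N$.*

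*Proof.* Choose $x$ so large that, with probability at least $1-\eta/4$, the event in Lemma 2.1(c) holds and $|\ell_j|\le xN$ for all $j\le LN^2$. Take a scale $\rho\in[xN,2xN)$.

Apply Proposition 4.2, with $A=1$, starting from each multiple of $\lfloor\tau N^2/3\rfloor$ up to $LN^2$. Take $\theta$ so small that, with high probability, all the corresponding times $\kappa$ are at most $\tau N^2/3$. A route of length at most $s$ is $s$-descending. So (a) holds for some $\delta_1\in(0,\tau)$ in place of $\delta$, outside an event of probability $\eta/2$ in total.

Let $\delta\le\delta_1/100$, and take a scale $r\in(\delta_1N/16,\delta_1N/8]$. Suppose that a subtree violates (b). Its crossing has range at most $r/4$. By (a) for $\delta_1$, the crossing stays at least $r/2$ below the root of the subtree. The subtree also contains a label at least $r$ below the highest level of the crossing.

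By (4.1), for some multiple $h\le xN$ of $r/4$, one of the $h$-entries of this subtree carries an $r$-deep subtree with an $r$-central crossing of length at most $\delta N$. Given $\eta'>0$, Proposition 4.1 bounds the expected number of such entries by
$$\frac1{p(xN)}\cdot\frac{4xN}r\cdot\eta'p(r),$$
provided that $\delta$ is small. By Lemma 2.1(a), this is at most $\eta/2$ for small $\eta'$. ∎

## 5 Re-routing

We now prove that routes can be made to cross the tree a bounded number of times at negligible cost. The first proposition is the counterpart of the re-routing estimate of [GM21]. It will be deduced from the second.

**Proposition 5.1.** *For $L\ge1$ and $\varepsilon\in(0,1)$ there is $J$ such that, for large $N$, the following holds with probability at least $1-\varepsilon$. For every $m\le LN^2$, every route of length at most $LN$ from a top of $z_0$ to a top of $z_m$ has a $(J,\varepsilon N)$-simplification.*

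**Proposition 5.2.** *For $L\ge1$ and $\varepsilon\in(0,1)$ there is $J$ such that, for large $N$, the following holds with probability at least $1-\varepsilon p(N)$. Every crossing of $\mathcal T$ of length at most $LN$, with all levels at least $-LN$, has a $(J,\varepsilon N)$-simplification.*

In both proofs it suffices to obtain the statement with $\varepsilon$ replaced by a fixed multiple of it. The parameters are chosen in the following order.

1. Set $G=2L/\varepsilon+7$ and $A=8L/\varepsilon$.
2. Take $\eta$ from Lemma 2.3, for this $G$ and a constant $C_0$ depending only on $\mu$.
3. Take $\delta$ small, depending on $A$ and $\eta$, as specified in each proof.
4. Take an integer $I>16L/(\delta\varepsilon)$ and a small $\rho_0\le\varepsilon$.

Let $\mathcal R$ consist of the $I$ largest scales that are at most $\rho_0N$. Call a portion of a route or crossing *cheap* at scale $\rho$ if it is $\delta\rho$-monotone and has length at most $A\rho$.

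Consider a sequence of moves of length at most $LN$. By Lemma 2.2, there is $\rho\in\mathcal R$ for which the number of non-overlapping portions that are not cheap is at most
$$\frac{LN}{A\rho}+\frac{2LN}{\delta I\rho}<\frac{\varepsilon N}{4\rho}.\tag{5.1}$$
We call such a $\rho$ a *good scale* for the sequence.

### 5.1 Proof of Proposition 5.2

*Step 1: nodes.* Fix $\rho\in\mathcal R$. The root is a *node*. Another vertex is a node if its label differs by exactly $\rho$ from the label of its closest strict ancestor that is a node. The nodes form a tree, in which we speak of node-parents, node-children and node-grandchildren.

Call a node $x$ *eligible* if it has a node-grandchild $x''$ such that $S_{x''}$ is $\rho$-deep. Call $x$ *bad* if, for some such $x''$ with node-parent $x'$, a cheap crossing of $S_x$ jumps at a vertex $w$ on the path from $x'$ (included) to $x''$ (excluded). Both properties depend only on $S_x$. We claim that, for suitable $\delta$ and large $\rho$,
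$$\mathbb P[\text{the root is eligible}]\le p(\rho),\qquad\mathbb P[\text{the root is bad}]\le\eta p(\rho).\tag{5.2}$$

The first bound is (2.1), applied at the second node of the spine after $z_0$.

For the second bound, split the cheap crossing at $w$. Its first half runs along one side of the path from the root to $w$. Its second half, reversed, runs along the other side. One of these two gives a $\delta\rho$-descending route of length at most $A\rho$ that ends at a top of $w$. Neither involves the descendants of $x''$.

By (2.1), it remains to bound the probability that the random spine has such a route with $w$ between its first two nodes after $z_0$. In that case $\ell(w)>-2\rho$. Choose $\theta$ so small that $\kappa(\theta\rho)$ precedes the first of these nodes with probability at least $1-\eta/2$. Proposition 4.2, with $\eta/2$ in place of $\eta$, then supplies $\delta$.

*Step 2: counting chains.* Let $x_0$ be the root. A *chain* is a sequence of eligible non-root nodes $x_1,\dots,x_K$ with disjoint subtrees, listed in depth-first order. Its gaps $g_i$ must satisfy the following two conditions.

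- We have $\ell(x_i)\le\ell(x_{i-1})+g_i\rho$.
- Every vertex discovered after $S_{x_{i-1}}$, up to and including $x_i$, has label at least $\ell(x_{i-1})-g_i\rho$. For $i=1$, this applies to all vertices up to $x_1$.

Condition on the exploration up to the end of $S_{x_{i-1}}$, where $i\ge2$. Write $b=\ell(x_{i-1})$ and $g=g_i$. Among the vertices discovered later with label at most $b+g\rho$, consider those that have no strict ancestor of the same kind. Their subtrees are fresh, and $x_i$ must lie in one of them.

Once one of these subtrees is $3g\rho$-deep, no later one can contain $x_i$. So on average at most $1/p(3g\rho)$ of them are relevant.

Within each, the ancestral line of $x_i$ must stay at or above $b-g\rho$. Along the random spine, successive node labels form a simple random walk on $\rho\mathbb Z$. By (2.1) and the Green function of this walk, each subtree contains on average at most $Cg^2$ possible nodes $x_i$. By Lemma 2.1(a), the expected number of nodes satisfying the two conditions is therefore at most
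$$\frac{Cg^2}{p(3g\rho)}\le\frac{Cg^{\beta+3}}{p(\rho)}.$$
For $i=1$ there is a single subtree, and the bound is $Cg^2$.

The two conditions are decided when $x_i$ is discovered, at which time $S_{x_i}$ is fresh. The end of $S_{x_i}$ is a stopping time. So we may multiply these bounds by (5.2) and iterate. The hypothesis of Lemma 2.3 holds with $a=p(\rho)$.

Apply that lemma with $K_0=\varepsilon N/\rho$ at each $\rho\in\mathcal R$. The total probability of failure is at most
$$\sum_{\rho\in\mathcal R}p(\rho)\,2^{1-\varepsilon N/\rho}\le\varepsilon p(N)$$
if $\rho_0$ is small, by Lemma 2.1(a). From now on, assume that there is no failure.

*Step 3: a crossing determines a chain.* Let $\gamma$ be a crossing as in the statement, oriented in contour order. Let $\rho$ be a good scale for $\gamma$. A jump is *deep* if it skips a $4\rho$-deep subtree.

For a deep jump at $w$, let $x'$ be the last node on the ancestral line of $w$, including $w$ itself. Let $x(w)$ be the node-parent of $x'$, or the root if $x'$ is the root. Then
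$$|\ell(w)-\ell(x(w))|<2\rho.$$
Consequently, replacing the crossing of $S_{x(w)}$ by a climb, a jump at $x(w)$ and a descent adds at most $4\rho$ to the length. If some $x(w)$ is the root, this already gives the required simplification.

Otherwise, let $x_1,\dots,x_K$ be those $x(w)$ that have no strict ancestor of this form. Choose $w_i$ with $x(w_i)=x_i$. The path from $w_i$ to a descendant of label $\ell(w_i)-4\rho$ contains a node-grandchild of $x_i$ whose subtree is $\rho$-deep. So $x_i$ is eligible. Moreover, if $x_i$ is not bad, then the crossing of $S_{x_i}$ made by $\gamma$ is not cheap.

For $i\ge2$, let $s_i$ be the length of $\gamma$ between its jumps at $w_{i-1}$ and $w_i$. Let $s_1=LN$. Every vertex between $S_{x_{i-1}}$ and $x_i$ is either visited by $\gamma$ or lies in a skipped subtree that is not $4\rho$-deep. Thus the $x_i$ form a chain with gaps $g_i=\lceil s_i/\rho\rceil+6$, and
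$$\sum_i g_i\le2LN/\rho+7K.$$

Suppose that $K\ge\varepsilon N/\rho$. Then this sum is at most $GK$, so at least $K/2$ of the $x_i$ are not bad. This contradicts (5.1). Hence $K<\varepsilon N/\rho$.

*Step 4: the simplification.* Replace the crossing of each $S_{x_i}$ by a single jump, as in Step 3. The remaining $K+1$ portions contain no deep jump, so Lemma 3.2(a) applies to them with $r=4\rho$. The resulting loose path has $K$ jumps, and its length exceeds $|\gamma|$ by at most $12\rho(K+1)\le24\varepsilon N$. Since $\rho\ge2^{-I}\rho_0N$, the number $K$ is bounded independently of $N$. ∎

### 5.2 Proof of Proposition 5.1

*Step 1: blocks.* Fix $\rho\in\mathcal R$ and put $b_0=0$. Let $b_{i+1}$ be the first $j>b_i$ for which either $|\ell_j-\ell_{b_i}|=\rho$ or $z_j$ carries a $\rho$-deep hanging subtree. The intervals $(b_i,b_{i+1}]$ are the *blocks*. Up to shifts, they are i.i.d.

By Lemma 2.1(b), the label displacement of a block has absolute value $\rho$ with probability at least $c$. Also, the length of a block divided by $\rho^2$ is tight in $(0,\infty)$ as $\rho\to\infty$.

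A route *touches* a block if it $\delta\rho$-approaches one of its vertices. A *triple* of consecutive blocks is *bad* if some cheap route from its beginning to its end touches the middle block. We claim that, for suitable $\delta$ and large $\rho$,
$$\mathbb P[\text{a given triple is bad}]\le\eta.\tag{5.3}$$

Choose $t>0$ small and put $D=\lceil t\rho^2\rceil$. With probability at least $1-\eta/3$, all three blocks have lengths in $[2D,\rho^2/t]$. Consider the spine read forwards from the beginning of the triple, and read backwards from each multiple of $D$ up to $3\rho^2/t$. There are at most $3t^{-2}+2$ such readings. Choose $\theta$ so small that, with probability at least $1-\eta/3$, all their times $\kappa(\theta\rho)$ are at most $D$.

A cheap route that is descending and touches the middle block then offends Proposition 4.2 for the forward reading. If instead its reversal is descending, it offends that proposition for a backward reading that starts in the third block, at least $D$ steps from the middle block. A union bound gives (5.3).

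*Step 2: few blocks are touched.* There are three ways to group the blocks into disjoint consecutive triples. Fix one. The labels at the ends of the triples form a symmetric random walk, with steps bounded by $3\rho$ and variance at least $c\rho^2$.

A *chain* is an increasing sequence of triples, with gaps defined as follows. Let $b$ be the label at the end of the previous term, or at the beginning of the grouping for the first term. Gap $g$ means that the next term begins at a label at most $b+g\rho$, before the walk has fallen below $b-g\rho$.

The expected number of triples satisfying this condition is at most $Cg^2$. By (5.3) and the Markov property, Lemma 2.3 applies with $a=1$. Take $K_0=\varepsilon N/\rho$. For small $\rho_0$, its conclusion holds for all three groupings and all $\rho\in\mathcal R$, outside an event of probability $\varepsilon$.

Let $\gamma$ be a route as in the statement, and let $\rho$ be a good scale for it. Apart from the first block and the last two, each touched block is the middle of a triple contained in $[0,m]$. Consider the $K$ such triples in one grouping, and choose an approach in each.

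Let $s_i$ be the length of $\gamma$ between the $(i-1)$th and $i$th chosen approaches, counting from the start of $\gamma$ when $i=1$. The label of a spine vertex is never below the level at which $\gamma$ passes it. So these triples form a chain with gaps $\lceil s_i/\rho\rceil+6$.

On a triple that is not bad, $\gamma$ is not cheap. As in Section 5.1, (5.1) gives $K<\varepsilon N/\rho$. Hence $\gamma$ touches at most $3\varepsilon N/\rho+3$ blocks.

*Step 3: re-routing in touched blocks.* Suppose that $(b_i,b_{i+1}]$ is touched at $z_j$. Suppose that $\gamma$ leaves $z_{b_i}$ at level $y$ and leaves $z_{b_{i+1}}$ at level $y'$. For the last block, replace $b_{i+1}$ by $m$ and let $y'$ be the final level. The intervening portion has length at least
$$2(\ell_j-\delta\rho)-y-y'.$$

Replace it by the following loose path. Move vertically to level $\ell_{b_i}-2\rho$, and then horizontally to $z_{b_{i+1}}$. This is possible because no $\rho$-deep subtree hangs in between. Then climb to the top, jump to the required corner, and descend to level $y'$. The new length is at most
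$$\ell_{b_i}+\ell_{b_{i+1}}-y-y'+5\rho.$$
So each touched block costs one jump and at most $10\rho$ in extra length. The total extra length is at most $60\varepsilon N$.

*Step 4: the other blocks.* In an untouched block, $\gamma$ makes no jump on the spine. It enters and leaves each subtree hanging from $z_j$ at levels below $\ell_j-\delta\rho$. If that subtree is not $\delta\rho/2$-deep, both levels are below all its labels. Its crossing can then be replaced by horizontal and vertical moves at no extra cost.

Choose $x$ so that, outside an event of probability $\varepsilon$, at most $1/p(xN)$ subtrees hang from the spine up to index $LN^2$, and the spine labels there are bounded by $xN$. Let $\rho_*=\min\mathcal R$. By Lemma 2.1(a) and Markov's inequality, there is a constant $J_1$ such that, outside a further event of probability $\varepsilon$, at most $J_1$ of these subtrees are $\delta\rho_*/2$-deep.

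Apply Proposition 5.2 with $L+x+1$ in place of $L$, and with $\varepsilon'$ so small that
$$\varepsilon'J_1\le\varepsilon,\qquad\varepsilon'p(N)/p(xN)\le\varepsilon.$$
Outside one more event of probability $\varepsilon$, its conclusion holds for all the hanging subtrees. Simplifying the at most $J_1$ remaining crossings adds a bounded number of jumps and at most $\varepsilon N$ to the length. ∎

## 6 Proof of main theorems

### 6.1 Transfer to the conditioned tree

Now let $N=N_n$. Let $T_n^+$ be $T_n$ with a new leaf $o$ attached above its root, with an independent uniform label increment. We root $T_n^+$ at $o$. This does not affect (2.2).

Write $d(u,v)$ for the least length of a sequence of moves between tops of $u$ and $v$ in $T_n^+$. Then $d\le d_n+4$ on $T_n$. Indeed, a shortest sequence in $T_n$ can be taken to pass the root corner at most once, and it can dip by two levels to pass $o$.

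A *$\tau$-anchor* is a vertex with at least $\tau n$ descendants whose height is a positive multiple of $\lceil\tau N^2\rceil$ and is at most $N^2/\tau$.

**Lemma 6.1.**

(a) *Up to a shift of the labels, the law of $T_n^+$ is invariant under re-rooting at a uniform leaf other than $o$.*

(b) *Let $\mathcal P$ be a property of finite spines that does not involve the subtrees at their two ends. For large $n$, the probability that the ancestral line of some $\tau$-anchor has $\mathcal P$ is at most*
$$C_\tau\max_{j\le N^2/\tau}\mathbb P[(z_0,\dots,z_j)\text{ has }\mathcal P],$$
*where $C_\tau$ depends only on $\tau$ and $\mu$.*

(c) *For $\varepsilon>0$ there are $k$ and $\tau$ such that the following holds for large $n$ with probability at least $1-\varepsilon$. Let $u_1,\dots,u_k$ be independent uniform leaves. Every contour interval of $\varepsilon n$ corners contains one of these leaves. For each $i$, it also contains a corner of a $\tau$-anchor of the tree re-rooted at $u_i$.*

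Part (a) is a symmetry of the tree. It does not move the marked vertex $v_*$ of the map.

*Proof.* The weight $\prod_{x\ne o}\mu(\deg x-1)$ and the number of leaves are unchanged by re-rooting at a leaf. This gives (a).

By the Otter–Dwass formula and the stable local limit theorem, $\mathbb P[|\mathcal T|=s]\asymp1/(sB_s)$ for large admissible $s$. Hence $\mathbb P[|\mathcal T|=s]\le C_\tau\mathbb P[|\mathcal T|=n]$ for $\tau n\le s\le n$. Now apply (2.1) at each of the at most $\tau^{-2}$ anchor heights, letting the size of the anchor's subtree make up the total. This gives (b).

The offspring numbers in depth-first order are i.i.d. variables conditioned on an event of polynomial probability. A Chernoff bound shows that, with high probability, every interval in (c) contains at least $c\varepsilon n$ leaves. This determines $k$.

Since $H$ is nowhere monotone, every interval contains an excursion of $H$ above some level. Apply this to finitely many intervals of length $\varepsilon/10$ covering the circle. By (2.2), for small $\tau$ each of them contains a $\tau$-anchor with probability as close to one as we wish. Part (a) extends this to the $k$ re-rooted trees. ∎

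**Proposition 6.2.** *For $\varepsilon>0$ there is $J$ such that, for large $n$, the following holds with probability at least $1-\varepsilon$. Any two tops, of vertices $u$ and $v$ of $T_n^+$, are joined by a loose path with at most $J$ jumps and length at most $d(u,v)+\varepsilon N$.*

*Proof.* Each choice below excludes an event of arbitrarily small probability. By (2.2), choose $\varepsilon'$ so that corners within contour distance $\varepsilon'n$ satisfy $d^\circ\le\varepsilon N/10$. Take $k$ and $\tau$ from Lemma 6.1(c) for $\varepsilon'$. Take $L\ge1/\tau$ so that $d\le LN$ everywhere.

Apply Proposition 5.1 with an error parameter much smaller than $\varepsilon/(kC_\tau)$. By Lemmas 3.1 and 6.1(a),(b), each $u_i$ is joined to each of its anchors $x$ by a loose path with a bounded number of jumps and length at most $d(u_i,x)+\varepsilon N/2$.

Given two corners, choose $u_i$ within contour distance $\varepsilon'n$ of the first. Choose one of its anchors within that distance of the second. Lemma 3.2(b), the bound $d\le d^\circ+2$ and the triangle inequality finish the proof. ∎

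### 6.2 Proof of Theorem 1.1

Let $D_n(s,t)$ be $\sqrt{3/2}\,N^{-1}$ times the $d_n$-distance between the vertices at contour times $\lfloor(2n-2)s\rfloor$ and $\lfloor(2n-2)t\rfloor$. The bound $d_n\le d^\circ+2$ and (2.2) show that $(D_n)$ is tight for uniform convergence, with continuous limits.

Take a subsequence along which $D_n$ converges jointly with the processes in (2.2). By Skorokhod's theorem, we may assume that the convergence is almost sure. The limit $D$ is a continuous pseudometric with $D\le d_Z$. We show that $D=D^*$.

*Step 1: $D\le D^*$.* It suffices to show that $D$ vanishes on each class of $\{d_H=0\}$.

Suppose first that $s<t$, that $H_s=H_t$, and that $H>H_s$ on $(s,t)$. By considering heights slightly above $H_s$, we can approximate $s$ and $t$ by the first and last corners of a single vertex. So $D(s,t)=0$. This deals with finite classes.

An infinite class comes from a jump of $X$, which is the limit of jumps of $X_n/B_n$. The corners of the vertex responsible for the discrete jump occur at the subsequent first passage times of the Łukasiewicz path. The depth-first and contour parametrizations agree in the limit, since heights are $o(n)$. Thus every time in (2.3) that corresponds to a continuity point of the passage time in $x$ is a limit of such corners. These times are dense in the class, so $D$ vanishes on it.

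*Step 2: $D^*\le D$.* With probability at least $1-\varepsilon$, the event in Proposition 6.2 occurs for infinitely many $n$. On this event, fix $s,t$, and take the loose paths between the corresponding corners.

Cut each path at its at most $J$ jumps, and pass to a subsequence along which all the cut times converge. The two ends of a jump converge to times at $d_H$-distance zero. Lemma 3.2(b) then gives a sequence as in (1.1) with
$$\sum_i d_Z(s_i,t_i)\le D(s,t)+\sqrt{3/2}\,\varepsilon.$$
Since $\varepsilon$ is arbitrary, $D^*\le D$ almost surely.

*Step 3: conclusion.* Every subsequential limit of $D_n$ has the law of $D^*$. The contour parametrization therefore gives correspondences between $Q_n$ and $\mathbf S_\alpha$ whose distortion tends to zero; the vertex $v_*$ is adjacent to a tree vertex. The $i$th vertex in depth-first order is first visited at contour time $2i-o(n)$, uniformly in $i$. So the same parametrization asymptotically couples $\nu_n$ with $\mathrm{Vol}$. ∎

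### 6.3 Proof of Theorem 1.2

We first transfer Proposition 4.3 to $T_n^+$. Fix $\tau>0$. Consider any path $z_0,\dots,z_m$ in $T_n^+$, and indices
$$\tau N^2\le i<k\le m-\tau N^2.\tag{6.1}$$
By (2.2), the parts of the tree beyond $z_i$ and beyond $z_k$ occupy contour intervals of at least $\varepsilon n$ corners. This holds simultaneously for all such paths, with probability close to one if $\varepsilon$ is small.

By Lemma 6.1(c), the path $z_i,\dots,z_k$ then lies on the line from one of the sampled leaves to one of its anchors. By Lemma 6.1(a),(b), the conclusions of Proposition 4.3 hold for all routes from $z_i$ to $z_k$ satisfying (6.1). The probability of failure, for large $n$, tends to zero with $\delta$.

We work in the coupling of Section 6.2. Apply the preceding statement to $\tau=1,1/2,1/3,\dots$ with summable failure probabilities, and use a diagonal argument. On an event of probability arbitrarily close to one, there is a random subsequence along which the following holds for every such $\tau$, for some $\delta>0$ and all large $n$:

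$(\ast)$ Every route of length at most $\delta N$ satisfying (6.1) has properties (a) and (b) of Proposition 4.3.

*Step 1: one-sided minima of $Z$ are leaves.* We show that if $Z\ge Z_s$ on a non-trivial arc with endpoint $s$, then the $d_H$-class of $s$ is $\{s\}$. A statement of this kind is proved for stable snakes in [ACM24b], and for the Brownian snake in [LGP08].

Suppose that the class of $s$ is non-trivial. Choose $t'$ in the arc with $d_H(s,t')>0$. Choose $t''$ in another component of the complement of $s$ in the tree coded by $H$. Approximate $s,t',t''$ by corners $c_n,c_n',c_n''$, and let $w_n$ be the branch point of their three vertices.

The vertex $w_n$ is at tree distance $o(N^2)$ from $c_n$, so its label is $\ell(c_n)+o(N)$. It is at tree distance of order $N^2$ from $c_n'$ and from $c_n''$.

One side of the tree path from $c_n'$ to $w_n$ lies in the contour arc between $c_n'$ and $c_n$. All labels on that arc are at least $\ell(c_n)-o(N)$. Moving horizontally one level below their minimum gives a route of length zero that $o(N)$-approaches $w_n$. For small $\tau$, this contradicts $(\ast)$ on the path from $c_n'$ to $c_n''$.

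*Step 2: the zero set of $D^*$.* Suppose that $D^*(s,t)=0$ and $d_H(s,t)>0$. Then $Z_s=Z_t$. By Section 6.2 and Lemma 3.1, there are routes of length $o(N)$ between vertices approximating $s$ and $t$. The tree paths $z_0,\dots,z_m$ between these vertices have length of order $N^2$.

By $(\ast)$, for each small $\tau$ the route stays on one side of the part of this path that is more than $3\tau N^2$ steps from both ends. All labels on that side of this part are at least $\ell(z_0)-\tau N-o(N)$. After passing to a subsequence, we may assume that the side is always the same.

Let $n\to\infty$ and then $\tau\to0$. The corresponding contour arcs increase to an arc with endpoints $s',t'$ such that
$$d_H(s,s')=d_H(t,t')=0,$$
and $Z\ge Z_s=Z_{s'}=Z_{t'}$ on this arc. Hence $d_Z(s',t')=0$. By Step 1, $s'=s$ and $t'=t$. This proves the non-trivial implication in the first assertion of the theorem.

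*Step 3: the topology.* For $g\in\{H,Z\}$, form a closed disc from
$$\{(t,x):t\in\mathbb R/\mathbb Z,\ \min g-1\le x\le g_t\}$$
by collapsing the bottom circle to a point. Partition this disc into the bottom piece $\{x\le\min g\}$ and the maximal horizontal arcs above it, some of which are points. The resulting equivalence relation is closed. Each piece meets the graph of $g$ in exactly one class of $\{d_g=0\}$.

Glue the two discs along the graphs of $H$ and $Z$ to obtain a sphere, and merge pieces that meet. A $Z$-piece that is not a point meets the graph only at one-sided minima of $Z$. By Step 1, the $H$-piece at each such time is a point, or is the bottom piece, which meets the graph only at $0$.

Every merged piece is therefore a point, an arc, a disc, or a disc with an arc or a second disc attached at one point. Each is a continuum that does not separate the sphere. The merged relation is closed, because it is a finite union of compositions of closed relations on a compact space. It has more than one class.

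By Moore's theorem [Moo25], the quotient is homeomorphic to $\mathbb S^2$. Every piece meets the circle, so by Step 2 this quotient is the circle modulo $\{D^*=0\}$. Since $D^*$ is continuous, the natural map from the quotient to $\mathbf S_\alpha$ is a continuous bijection from a compact space to a metric space. It is therefore a homeomorphism. ∎

## Appendix A Index of notation

| Symbol | Meaning | Section |
|---|---|---|
| $T_n$, $Q_n$, $d_n$ | conditioned tree, quadrangulation, graph distance | 1.2 |
| $N$ | order of magnitude of labels and distances | 1.2 |
| $H$, $Z$, $D^*$ | limiting height, labels and metric | 1.2 |
| $\mathcal T$, $S_x$ | unconditioned tree, subtree at $x$ | 2.1 |
| $p(r)$, $Y_h$ | probability of being $r$-deep, number of $h$-entries | 2.1 |
| $z_j$, $\ell_j$ | spine vertices and their labels | 2.2 |
| $d^\circ$ | least length of a loose path without jumps | 3.3 |
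| $\kappa(h)$ | first rise of the spine labels by $2h$ | 4.2 |
| $\mathcal R$ | scales used for re-routing | 5 |
| $T_n^+$, $d$ | tree with an added root leaf, least length of a route | 6.1 |
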